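\documentclass[leqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Hh}{\mathbb H}
\newcommand{\X}{\mathbb X}
\newcommand{\Y}{\mathbb Y}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\e}{\varepsilon}
\newcommand{\se}{\sqrt\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\ba}{\mathbf a}
\newcommand{\tw}{\tilde\omega}
\newcommand{\jb}[1]{\langle #1\rangle}
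\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[The steady Prandtl expansion for flow past a body]{On the Steady Prandtl Boundary Layer Expansion for Flow Past a Body}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the 2D steady Navier--Stokes equations with the no-slip condition outside a semi-infinite body with a rounded nose. Whenever the Prandtl layer issuing from the stagnation point stays attached, we construct a Navier--Stokes flow in the whole fluid domain for small viscosity, and we justify the boundary layer expansion uniformly from the stagnation point to infinity. There is no inflow boundary and no external force. The result applies to a parabola in a uniform stream. It also gives a flow past a semi-infinite flat plate which obeys the Blasius law, provided the leading edge is thickened on the scale of the viscous length.
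\end{abstract}
\maketitle

\section{Introduction}

Let $\Omega\subset\R^2$ be the region outside a semi-infinite body. We study the steady Navier--Stokes equations for $\mathbf U^\e=[U^\e,V^\e]$,
\begin{equation}\label{NS}
\left\{
\begin{aligned}
&\mathbf U^\e\cdot\nabla\mathbf U^\e-\e\Delta\mathbf U^\e+\nabla P^\e=0,\qquad \nabla\cdot\mathbf U^\e=0\quad\text{in }\Omega,\\
&\mathbf U^\e|_{\p\Omega}=0,
\end{aligned}
\right.
\end{equation}
as $\e\to0$. The expected limit is a potential flow, which slips along the body. According to Prandtl \cite{Pr}, the slip is removed in a layer of width $\se$. This layer is born where the stream meets the body, and it is determined by the potential flow alone. The basic examples are the flat plate of Blasius \cite{Bl} and the parabola, for which there are formal expansions \cite{VD} and numerical solutions \cite{Da,DW}.

Let us recall what has been proved. For the steady Prandtl equations, the existence theory is due to Oleinik, see \cite{OS}. Higher regularity is studied in \cite{GI2,WZ}, the downstream behaviour in \cite{Se,Iy}, and separation in \cite{DM}. The first justification of a steady expansion was given by Guo and Nguyen \cite{GN}, for a moving plate. For a wall at rest, Guo and Iyer \cite{GI} treated a short interval, and G\'erard-Varet and Maekawa \cite{GM} treated forced periodic shear layers; see also \cite{CWZ}. Gao and Zhang \cite{GZ,GZ2} allowed non-shear Euler flows on a short interval, and concave layers under a shear flow on any finite interval. Iyer and Masmoudi \cite{IM} reached downstream infinity for inflow data close to a Blasius profile. Axisymmetric flows in a short pipe are considered in \cite{GLMZ}. In these works the layer is either sustained by a force or prescribed on an artificial inflow boundary. Without such data, expansions are known in a disk with a moving wall \cite{FGLT}, for sink flow in a convergent channel \cite{GX}, and under strong suction \cite{MWWWW}.

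To our knowledge, none of the existing results covers a stream that meets a body. Near the stagnation point the local Reynolds number is of order one, so the full linearized Navier--Stokes operator has to be inverted there. There is no inflow section from which an energy estimate could start. Moreover the layer is infinitely long, lies under a non-shear flow, and need not be concave. For the flat plate, even the existence of a solution is a long-standing question, see \cite{BW}. The purpose of this paper is to justify the expansion for flow past a body.

We describe the body by a conformal map. Let $\Hh=\{\zeta=\xi+i\eta:\eta>0\}$ and $\jb{\cdot}=(1+|\cdot|^2)^{1/2}$. Let $S^\gamma$ be the class of smooth functions on $\R$ or on $\overline\Hh$ whose derivatives of order $j$ are $O(\jb{\cdot}^{\gamma-j})$, for every $j\geq0$. We assume that $\Omega=Z(\Hh)$, where $Z$ is holomorphic and injective in $\Hh$, smooth on $\overline\Hh$, and
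\begin{equation}\label{HZ}
Z'\neq0\ \text{ on }\overline\Hh,\qquad
\frac{Z''}{Z'}-\frac{1-\beta_\infty}{\zeta+i}\in S^{-1-\mu}
\quad\text{for some }0\le\beta_\infty<2,\ 0<\mu\le1 .
\end{equation}
Thus the body opens at infinity with angle $\pi\beta_\infty$. No symmetry is assumed. The Euler flow is the one with stream function $\xi\eta$. Its velocity at $X+iY=Z(\zeta)$ is $U^0+iV^0=\overline{\zeta/Z'(\zeta)}$. It has exactly one stagnation point, $Z(0)$, and it is uniform at infinity when $\beta_\infty=0$. The logarithmic derivative of the slip speed $|s/Z'(s)|$ with respect to $\log|s|$ is
\begin{equation}\label{beta}
\beta(s)=1-s\re\frac{Z''(s)}{Z'(s)},\qquad s\in\R .
\end{equation}
We have $\beta(0)=1$ and $\beta-\beta_\infty\in S^{-\mu}$. The pressure gradient is adverse exactly where $\beta<0$.

In the layer one expects the stream function $\se\,\xi f(\xi,\eta/\se)$. With $D=s\p_s$, the Prandtl equations for $f(s,y)$ take G\"ortler's form \cite{Go}:
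\begin{equation}\label{Pr}
\left\{
\begin{aligned}
&f_{yyy}+ff_{yy}+\beta(1-f_y^2)=f_yDf_y-f_{yy}Df,\\
&f|_{y=0}=f_y|_{y=0}=0,\qquad f_y|_{y\to\infty}=1 .
\end{aligned}
\right.
\end{equation}
No initial datum is given. If $\beta$ is a constant $b$, the solutions independent of $s$ are the Falkner--Skan profiles $f_b$. We use the following classical facts (\cite[Chapter XIV]{Ha}, \cite{IK}). There is a number $\beta_*<0$, numerically $-0.1988$, such that for every $b>\beta_*$ there is a profile with $f_b''(0)>0$ and $0<f_b'<1$ on $(0,\infty)$. For $b\ge0$ it is unique, $f_b''>0$, and $1-f_b'$ decays with all derivatives faster than any power. Here $f_0$ is the Blasius profile and $f_1$ is the Hiemenz profile.

In von Mises variables, $w=f_y^2$ is regarded as a function of $s$ and $p=f$, and \eqref{Pr} becomes
\begin{equation}\label{VM}
Dw-pw_p-\sqrt w\,w_{pp}=2\beta(1-w).
\end{equation}
We say that \emph{the layer is attached} if \eqref{VM} has a classical solution on $\{s\ne0,\ p>0\}$ such that
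\begin{equation}\label{att}
c\min(p,1)\le w\le C\min(p,1)
\end{equation}
for some constants $c,C>0$. The profile is then given by $y=\int_0^{f(s,y)}w(s,p)^{-1/2}dp$. We will show that it is unique and smooth, and that it connects $f_1$ at $s=0$ to $f_{\beta_\infty}$ at $s=\pm\infty$. Our first result is the following.

\begin{theorem}\label{main1}
Assume \eqref{HZ}, and assume that the layer is attached. There are $\e_0,C>0$, depending only on $Z$, such that for $0<\e\le\e_0$ the equations \eqref{NS} have a smooth solution in $\Omega$ which satisfies
\begin{equation}\label{est1}
\Big|(U^\e+iV^\e)(Z(\zeta))-\frac{\xi f_y(\xi,\eta/\se)-i\eta}{\overline{Z'(\zeta)}}\Big|\le\frac{C\se}{|Z'(\zeta)|}\qquad\text{for all }\zeta\in\overline\Hh,
\end{equation}
and whose vorticity on the wall satisfies
\begin{equation}\label{est2}
\Big|\se\,|Z'(s)|^2(U^\e_Y-V^\e_X)(Z(s))-sf_{yy}(s,0)\Big|\le C\se\,\jb s^{1/2}\qquad\text{for all }s\in\R .
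\end{equation}
The layer is attached whenever $\inf\beta>\beta_*$, and in particular whenever the pressure gradient is favourable.
\end{theorem}

Since $f_{yy}(s,0)$ is bounded below by a positive constant, \eqref{est2} shows that the wall shear of the Navier--Stokes flow has no zero outside an $O(\se)$ neighbourhood of $Z(0)$. The theorem applies to the rounded wedges $Z=(\zeta+i)^{2-b}$, $0\le b<2$, for which $\beta=(1+bs^2)/(1+s^2)$. For the parabola it gives the following statement.

\begin{corollary}\label{parabola}
Let $\Omega=\{Y^2>2X+1\}$ and $Z=\frac12(\zeta+k+i)^2$, where $k$ is real and $k^2<4\beta_*(\beta_*-1)\approx0.95$. For all small $\e$, \eqref{NS} has a solution satisfying \eqref{est1} and \eqref{est2}. It tends to $[1,0]$ as the distance from the body tends to infinity.
\end{corollary}

The symmetric Euler flow corresponds to $k=0$. For $k\neq0$ the stagnation point is off the axis, and the pressure gradient is adverse on an unbounded part of the wall. In particular, the velocity at infinity does not determine the viscous flow.

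Our second result concerns the problem of Prandtl and Blasius. Put
\[
u_B^\e(X,Y)=f_0'\Big(\frac{|Y|}{\sqrt{2\e X}}\Big)\quad\text{for }X>0,\qquad u_B^\e(X,Y)=1\quad\text{for }X\le0 .
\]

\begin{theorem}\label{main2}
There are constants $\ell,C>0$ and a continuous function $\mathfrak h\ge0$, supported in $[0,\ell]$, with the following property. Let $K=\{X\ge0,\ |Y|\le\mathfrak h(X)\}$. For every $\e>0$, the equations \eqref{NS} have a smooth solution in $\Omega=\R^2\setminus\e K$ such that
\begin{equation}\label{est3}
|U^\e-u_B^\e|+|V^\e|\le C\Big(\frac{\e}{\e+|X|+|Y|}\Big)^{1/2}\quad\text{in }\Omega,
\end{equation}
and
\begin{equation}\label{est4}
\Big|\pm\sqrt{2\e X}\,U^\e_Y(X,\pm0)-f_0''(0)\Big|\le C\Big(\frac\e X\Big)^{1/4}\quad\text{for }X>\ell\e .
\end{equation}
\end{theorem}

The obstacle $\e K$ is exactly the half-line $\{X\ge0,\ Y=0\}$, except within distance $O(\e)$ of the leading edge. This distance is much smaller than the width $\se$ of the layer. We do not remove the thickening. The perfectly sharp edge is a problem without a small parameter, and it is not solved here. Bounded bodies are not covered either, and our solutions are only shown to be locally unique.

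Let us describe the proof. In the variables $\zeta/\se$ the layer has unit thickness from the stagnation point to infinity, and the outer flow moves towards the wall. Hence the vorticity of the remainder is confined to a strip. We combine this with an estimate for the quotient of the stream function by the Prandtl velocity. This multiplier is the one of Gao and Zhang \cite{GZ}, who built on \cite{GI}, and it was used in conformal coordinates by Gao and Xin \cite{GX}. In those papers it is coercive because of a smallness or a sign condition. Here it only gives an estimate up to a compact term. We remove that term by a blow-up argument, as is usual in gluing problems, which leads to two Liouville theorems. The first concerns the Navier--Stokes equations linearized at the Hiemenz flow. It holds because tangential differentiation adds damping to that operator. The second concerns the linearized Prandtl equations. It follows from the maximum principle for the von Mises unknown, which also underlies \cite{Iy,IM}.

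Section 2 contains the construction of an approximate solution. In Section 3 we invert the linearized operator, and in Section 4 we deduce the theorems. The facts about the Prandtl equations are proved in the Appendix.

\section{Construction of the approximate solution}

We write $A\lesssim B$ if $A\le CB$ with $C$ independent of $\e\in(0,1]$, and $A\asymp B$ if $A\lesssim B\lesssim A$. We set $\hat y=\min(y,1)$ and $\hat p=\min(p,1)$. A bound containing $\jb y^{-n}$ is meant for every $n$, with a constant depending on $n$. We denote by $\cS^\gamma$ the class of smooth functions on $\R\times[0,\infty)$ such that
\[
|\p_s^j\p_y^kg|\lesssim\jb s^{\gamma-j}\jb y^{-n}\qquad\text{for all }j,k .
\]

Put $\delta=\se$, $\zeta=\delta(x+iy)$ and $s=\delta x$. From now on $\nabla$ and $\Delta$ act in $(x,y)\in\Hh$, and $\nabla^\perp=(\p_y,-\p_x)$. If $\e\Psi$ is the stream function of $\mathbf U^\e$, then
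\begin{equation}\label{vel}
U^\e+iV^\e=\frac{\delta(\Psi_y-i\Psi_x)}{\overline{Z'}},\qquad U^\e_Y-V^\e_X=\frac{\Delta\Psi}{|Z'|^2}.
\end{equation}
Let $\ba=\nabla\log|Z'|^2$. By \eqref{HZ}, $\nabla\cdot\ba=0$ and $|\nabla^j\ba|\lesssim(\delta/\jb\zeta)^{j+1}$. Both sides of the vorticity equation acquire the same factor under a conformal map, and $\Omega$ is simply connected. Hence it is enough to solve
\begin{equation}\label{NPsi}
\left\{
\begin{aligned}
&\cN(\Psi):=\nabla^\perp\Psi\cdot(\nabla-\ba)\Delta\Psi-(\nabla-\ba)\cdot(\nabla-\ba)\Delta\Psi=0\quad\text{in }\Hh,\\
&\Psi|_{y=0}=\Psi_y|_{y=0}=0 .
\end{aligned}
\right.
\end{equation}
The Euler flow is $\Psi=xy$.

\subsection{The zeroth-order profile}
The three statements of this subsection are proved in the Appendix.

\begin{proposition}\label{profile}
If $\inf\beta>\beta_*$, the layer is attached. If the layer is attached, then $f$ is unique, extends to a smooth solution of \eqref{Pr} on $\R\times[0,\infty)$, and
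\[
f(0,\cdot)=f_1,\qquad f_y\asymp\hat y,\qquad f_y-f'_{\beta_\infty}\in\cS^{-\mu}.
\]
\end{proposition}

Let $u=f_y$ and $v=f+Df$. The linearized Prandtl operator is
\begin{equation}\label{P}
\cP\phi=uD\phi_y-u_yD\phi+\big(v_y-2(1-\beta)u\big)\phi_y-v\phi_{yy}-\phi_{yyy},
\end{equation}
and
\begin{equation}\label{Py}
\p_y\cP\phi=uD\phi_{yy}-u_{yy}D\phi+v_{yy}\phi_y-v\phi_{yyy}-2(1-\beta)(u\phi_y)_y-\phi_{yyyy}.
\end{equation}

\begin{lemma}\label{linPr}
For every $F\in\cS^0$ there is a solution of $\cP\phi=F$ with $\phi|_{y=0}=\phi_y|_{y=0}=0$ and $\phi_y\in\cS^0$. If $F(0,\cdot)=0$, then $\phi(0,\cdot)=0$.
\end{lemma}

For $s_*\in[-\infty,\infty]$, let $\cP_*$ and $u_*$ be defined on $\{s>0\}$ in the same way from $f(s_*s,y)$ and $\beta(s_*s)$. For $s_*=\pm\infty$ these mean $f_{\beta_\infty}$ and $\beta_\infty$.

\begin{lemma}\label{LiouP}
There is $N_0$, depending only on $Z$, with the following property. Let $N\ge N_0$, $\lambda\ge0$ and $0\le\alpha<\frac14$. Suppose that $\phi|_{y=0}=\phi_y|_{y=0}=0$, that
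\begin{equation}\label{growth}
\sup_{\tau>0}\ \tau^{2\alpha}\int_\tau^{2\tau}\!\!\int_0^\infty\big(\phi_y^2+\jb y^{2N}\phi_{yy}^2\big)\,dy\,ds<\infty,
\end{equation}
and that $\p_y\cP_*\phi+\lambda(u_*\phi_{yy}-u_{*yy}\phi)=0$ in the sense of distributions. Then $\phi=0$.
\end{lemma}

\subsection{The higher-order profiles}
In the layer we look for $\Psi\approx\delta^{-1}\Psi_0(s,y)+\Psi_1(s,y)$, where $\Psi_0=sf$. Let
\[
l_0=2\re\frac{Z''}{Z'}(s),\qquad l_1=-2\im\frac{Z''}{Z'}(s),\qquad \delta_s=\frac{\delta}{\jb s}.
\]
Then $l_0,l_1\in S^{-1}$, $sl_0=2(1-\beta)$, and by Taylor's formula
\begin{equation}\label{aexp}
\ba=\big(\delta l_0+\delta^2yl_1'+O(\delta_s^3y^2),\ \delta l_1+O(\delta_s^2y)\big).
\end{equation}
The terms of order $\delta^{-1}$ in $\cN$ are
\[
\p_y\big[\Psi_{0y}\Psi_{0sy}-\Psi_{0s}\Psi_{0yy}-\tfrac12l_0\Psi_{0y}^2-\Psi_{0yyy}\big].
\]
They vanish, since the bracket equals $s\beta$ by \eqref{Pr}. The terms of order one vanish if
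\begin{equation}\label{Psi1}
\p_y\cP\Psi_1=g:=(yl_1'\Psi_{0y}-l_1\Psi_{0s})\Psi_{0yy}-2l_1\Psi_{0yyy}.
\end{equation}
Note that $g\in\cS^0$ and $g(0,\cdot)=0$.

For $0\le\gamma<1$ the Poisson integral maps $S^\gamma(\R)$ into $S^\gamma(\overline\Hh)$. Indeed, the kernel gives the bound $\jb\zeta^\gamma$, and rescaled Schauder estimates give the derivatives. By Proposition \ref{profile},
\[
f=y-d(s)+\tilde f,\qquad \tilde f\in\cS^0,\qquad d-d_\infty\in S^{-\mu},
\]
for a constant $d_\infty$. Let $E_1$ be the sum of $-d_\infty\xi$ and the Poisson integral of $s(d_\infty-d)$. Then $E_1\in S^1$ is harmonic, $E_1(s,0)=-sd(s)$, and $e(s):=\p_\eta E_1(s,0)\in S^0$.

By \eqref{Py}, $\p_y\cP(ef)\in\cS^0$. At $s=0$ it equals $e(0)(f_1'f_1''-f_1f_1'''-f_1'''')=0$. We apply Lemma \ref{linPr} with $F=-\int_y^\infty(g-\p_y\cP(ef))$ and set $\Psi_1=ef+\phi$. Then \eqref{Psi1} holds, $\Psi_1(0,\cdot)=e(0)f_1$, and
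\[
\Psi_1=e(s)y+d_1(s)+\tilde\Psi_1,\qquad d_1\in S^0,\quad\tilde\Psi_1\in\cS^0 .
\]
Let $E_2\in S^0$ be the Poisson integral of $d_1$. The approximate solution is
\[
\Psi_a=xy+(\delta^{-1}E_1+E_2)(\delta x,\delta y)+x\tilde f(s,y)+\tilde\Psi_1(s,y)-\delta\,\p_\eta E_2(s,0)\,y\exp(-y).
\]

\begin{proposition}\label{approx}
We have $\Psi_a=\p_y\Psi_a=0$ on $y=0$, and
\begin{gather}
|\cN(\Psi_a)|\lesssim\delta_s\jb y^{-n},\label{res}\\
\nabla^\perp\Psi_a=(xu,-y)+\mathbf b,\qquad|\mathbf b|+\jb y|\nabla\mathbf b|\lesssim1,\label{str1}\\
|\Delta\Psi_a-xu_y|+\big|(\nabla-\ba)\Delta\Psi_a-(0,xu_{yy})\big|\lesssim\jb y^{-n}.\label{str2}
\end{gather}
As $\delta\to0$, $\Psi_a\to(x+e(0))f_1(y)$ in $C^\infty_{loc}(\overline\Hh)$.
\end{proposition}

\begin{proof}
The boundary conditions follow from those of $f$ and $\Psi_1$. The bounds \eqref{str1} follow from $E_1\in S^1$ and $E_2\in S^0$. We expand $E_1$ and $E_2$ in $\eta$, and we use that they are harmonic. This gives
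\begin{equation}\label{taylor}
\begin{aligned}
\big|\p_x^j\p_y^k(\Psi_a-\delta^{-1}\Psi_0-\Psi_1)\big|&\lesssim\delta_s^{j+1}\jb y^2,\\
\big|\p_x^j\p_y^k(\Delta\Psi_a-\delta^{-1}\Psi_{0yy}-\Psi_{1yy})\big|&\lesssim\delta_s^{j+1}\jb y^{-n}.
\end{aligned}
\end{equation}
These imply \eqref{str2} and the last assertion. Now insert \eqref{aexp} and \eqref{taylor} into \eqref{NPsi}. Up to powers of $\jb y$, the functions $\delta^{-1}\Psi_0$ and $\Psi_1$ have sizes $\delta_s^{-1}$ and $1$, and each $\p_x$ gains a factor $\delta_s$. The terms of sizes $\delta_s^{-1}$ and $1$ cancel by construction. Every other term is $O(\delta_s)$ and contains a rapidly decaying factor from $\Delta\Psi_a$. This proves \eqref{res}.
\end{proof}

\section{Estimates of the remainder}

Let $\Psi=\Psi_a+\phi$ and $\omega=\Delta\phi$. The linearization of $\cN$ at $\Psi_a$ is
\begin{equation}\label{L}
L\phi=\nabla^\perp\Psi_a\cdot(\nabla-\ba)\omega+\nabla^\perp\phi\cdot(\nabla-\ba)\Delta\Psi_a-(\nabla-\ba)\cdot(\nabla-\ba)\omega .
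\end{equation}
With $u=u(\delta x,y)$, we introduce the Rayleigh operator and a damped version of $L$:
\[
\cR\phi=u\Delta\phi-\phi\Delta u,\qquad L_\lambda=L+\lambda\cR,\qquad\lambda\ge0 .
\]
By Propositions \ref{profile} and \ref{approx},
\begin{equation}\label{form}
L_\lambda\phi=(x\p_x+\lambda)\cR\phi-y\omega_y-\Delta\omega+\mathbf B\cdot\nabla\omega+B_0\omega+\mathbf C\cdot\nabla\phi+C_0\phi,
\end{equation}
where $\mathbf B=\mathbf b+2\ba$, $B_0=-\ba\cdot\nabla^\perp\Psi_a-|\ba|^2-xu_x$, and
\begin{equation}\label{coef}
\begin{gathered}
u\asymp\hat y,\qquad|xu_x|\lesssim u,\qquad\jb x^j|\p_x^j\p_y^k(u-1)|\lesssim\jb y^{-n},\\
|(\mathbf B,B_0)|+\jb y|\nabla(\mathbf B,B_0)|\lesssim1,\qquad|\mathbf C|+|C_0|\lesssim\jb y^{-n}.
\end{gathered}
\end{equation}
The corresponding operator for the Hiemenz flow $xf_1(y)$, with $\ba=0$ and $u=f_1'$, is
\[
L^H_\lambda\phi=(x\p_x+\lambda)\cR\phi-f_1\omega_y-\Delta\omega+f_1''\phi_y .
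\]
It also has the form \eqref{form}--\eqref{coef}.

Let $\|\cdot\|$ be the norm of $L^2(\Hh)$. Let $\cH$ be the completion of $C_c^\infty(\Hh)$ for $\|\phi\|_\cH=\|\nabla\phi\|+\|\nabla^2\phi\|$. By Hardy's inequality,
\begin{equation}\label{hardy0}
\nabla\phi,\ \phi/y\in H^1_0(\Hh),\qquad\|\phi/y\|_{H^1}+\|\nabla\phi/y\|+\|\phi/y^2\|\lesssim\|\phi\|_\cH .
\end{equation}
Three parameters will be fixed below, in this order and independently of $\delta$: a large even integer $\Lambda$, a large integer $N\ge \max(N_0,2)$, and a small $\alpha\in(0,\frac14)$. Put
\[
r=\jb{(x,y)},\qquad m=y(1+y)^{N-1},\qquad\rho_R=\Big(\frac{Rr^2}{R^2+r^2}\Big)^\alpha\quad(R\ge1).
\]
The letter $\rho$ stands for one of the $\rho_R$ or for the constant $1$. Each such weight is bounded above and below, $\rho_1\asymp1$, and uniformly in $R$
\begin{equation}\label{rho}
|\nabla^j\rho|\lesssim\alpha r^{-j}\rho\ \ (j\ge1),\qquad\rho_R\asymp r^\alpha\min(r/R,R/r)^\alpha .
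\end{equation}
For $F=(F_0,F_1,F_2)$ we write $\Div F=F_0+\p_xF_1+\p_yF_2$, and we identify a scalar $F_0$ with $(F_0,0,0)$. Define
\begin{align*}
\|\phi\|_\rho&=\|\rho\phi\|_\cH+\|\rho m\omega\|+\|\rho m\nabla\omega\|,&\|\phi\|_\X&=\sup_{R\ge1}\|\phi\|_{\rho_R},\\
|F|_\rho&=\|\rho mF\|+\sup_{g\in H_0^1,\ \|g\|_{H^1}\le1}\int_{y<1}\frac{\rho|F||g|}{y},&\|F\|_\Y&=\sup_{R\ge1}|F|_{\rho_R}.
\end{align*}
Let $\X\subset\cH$ and $\Y$ be the spaces on which these norms are finite. Hardy's inequality gives $|F|_\rho\lesssim\|\rho\jb y^NF\|$. In particular $\cR:\X\to\Y$ is bounded. The main result of this section is the following.

\begin{proposition}\label{Prop}
There is $\delta_0>0$ such that, for $\delta\le\delta_0$ and $F\in\Y$, the equation $L\phi=\Div F$ has a unique solution $\phi\in\X$, and $\|\phi\|_\X\lesssim\|F\|_\Y$.
\end{proposition}

The next three lemmas use only \eqref{form} and \eqref{coef}, so they hold for $L_\lambda^H$ as well. We need the Hardy-type inequality of \cite{GI} and \cite[Lemma 3.1]{GZ}:
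\begin{equation}\label{hardy}
\|h\|^2\lesssim\theta\|\sqrt u\,h_y\|^2+\theta^{-2}\|uh\|^2,\qquad h\in H^1(\Hh),\quad0<\theta\le1 .
\end{equation}
It follows from $u\asymp\hat y$ by integrating $\p_y(y\chi^2(y/\theta)h^2)$, where $\chi$ is a cut-off function.

We call $T=\sum_{|\gamma|\le3}c_\gamma\p^\gamma$ a \emph{lower-order operator of size $k$} if
\[
|c_\gamma|+\jb y|\nabla c_\gamma|\le k\quad(|\gamma|=2,3),\qquad\jb y^{2-|\gamma|}|c_\gamma|\le k\quad(|\gamma|=0,1).
\]
Let $G\in H^1_0(\Hh)$ have bounded support. Integrate by parts once in the terms with $|\gamma|\ge2$, and use $\|G/y\|\lesssim\|\nabla G\|$. This gives
\begin{equation}\label{low}
|\jb{T\phi,G}|\lesssim k\,\big\||\nabla^2\phi|+|\nabla\phi|+|\phi|/y\big\|_{L^2(\Sigma)}\|\nabla G\|,
\end{equation}
where $\Sigma$ is the support of the coefficients.

\begin{lemma}\label{quot}
Let $\Hh_\ell=\Hh\cap\{r<\ell\}$ with $\ell\ge2$. Let $\phi\in H_0^2(\Hh_\ell)$, $\kappa=1/(\ell+\lambda)$, $u_\kappa=u+\kappa$ and $G=\phi/u_\kappa$. There are $c,C_1>0$, independent of $\ell$ and $\lambda$, such that
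\[
-\jb{L_\lambda\phi,G}\ge c\|\phi\|_\cH^2+(\lambda-C_1)\|u_\kappa\nabla G\|^2 .
\]
\end{lemma}

\begin{proof}
By density we may take $\phi\in C_c^\infty(\Hh_\ell)$. Put $P=\|u_\kappa\nabla G\|$ and $Q=\|\sqrt{u_\kappa}\,\nabla^2G\|$. Then $\|\phi\|_\cH\lesssim Q+\|\nabla G\|$.

For the Rayleigh term we write $\cR\phi=\nabla\cdot(u_\kappa^2\nabla G)-\kappa\omega$. Since $|xu_x|\lesssim u$,
\[
-\jb{(x\p_x+\lambda)\nabla\cdot(u_\kappa^2\nabla G),G}=(\lambda-\tfrac12)P^2-\|u_\kappa G_x\|^2+\int xu_xu_\kappa|\nabla G|^2\ge(\lambda-C)P^2 .
\]
For the normal transport we write $(1+\kappa)y=yu_\kappa+y(1-u)$, and we use
\[
\jb{yu_\kappa\omega_y,G}=\jb{y\omega_y,\phi}=\tfrac12\|\phi_x\|^2+\tfrac32\|\phi_y\|^2\ge0 .
\]
For the bi-Laplacian we have
\begin{align*}
\jb{\Delta\omega,G}&=\int\nabla^2(u_\kappa G):\nabla^2G\\
&=Q^2-\int\big(\Delta u\,|\nabla G|^2+\nabla^2u(\nabla G,\nabla G)+G\,\nabla\Delta u\cdot\nabla G\big)\ge Q^2-C\|\nabla G\|^2 .
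\end{align*}
What remains is $\kappa(x\p_x+\lambda)\omega$, a multiple of $y(1-u)\omega_y$, and the last four terms of \eqref{form}. On $\Hh_\ell$ these are lower-order operators of bounded size. Therefore
\[
-\jb{L_\lambda\phi,G}\ge Q^2+(\lambda-C)P^2-C(Q+\|\nabla G\|)\|\nabla G\| .
\]
By \eqref{hardy}, $\|\nabla G\|^2\lesssim\theta Q^2+\theta^{-2}P^2$. The lemma follows on taking $\theta$ small.
\end{proof}

We require $\Lambda\ge C_1$. We also introduce the modified vorticity
\[
\tw=\frac{\cR\phi}{u}=\omega-\frac{\Delta u}{u}\phi .
\]
By \eqref{coef} and \eqref{hardy0},
\begin{equation}\label{diff}
\|\rho\jb y^n(\tw-\omega)\|+\|\rho\jb y^n\nabla(\tw-\omega)\|\lesssim\|\rho\phi\|_\cH\quad\text{for every }n .
\end{equation}

\begin{lemma}\label{stream}
Let $\alpha$ be small, $0\le\lambda\le2\Lambda$, and let $\phi\in\cH$ solve $L_\lambda\phi=\Div F$. Then
\[
\|\rho\phi\|_\cH\lesssim|F|_\rho+\|\rho y\tw\| .
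\]
The last term can be omitted if $\lambda\ge\Lambda$.
\end{lemma}

\begin{proof}
Let $\varphi=\rho\phi$. The third-order coefficients of $L_\lambda$ are $O(r)$, with gradient $O(r/\jb y)$. Its second-order coefficients are $O(\Lambda)$, and its first-order coefficients are $O(r\jb y^{-n})$. Hence, by \eqref{rho},
\[
L_\lambda\varphi=\rho\Div F+T\varphi,
\]
where $T$ is a lower-order operator of size $C\Lambda\alpha$. Let $\chi_\ell=\chi(r/\ell)$, where $\chi=1$ on $[0,\frac14]$ and $\chi=0$ on $[\frac12,\infty)$. For the same reason, $[L_\lambda,\chi_\ell]$ is a lower-order operator of size $C\Lambda$, supported in $r\ge\ell/4$.

Apply Lemma \ref{quot} to $\chi_\ell\varphi$, so that $G=\chi_\ell\varphi/u_\kappa$. The function $g=|\nabla\varphi|+|\varphi|/y$ lies in $H^1_0$, and $\|g\|_{H^1}\lesssim\|\varphi\|_\cH$. We have $|\nabla G|+|G|/y\lesssim g/\hat y$. It follows that
\begin{equation}\label{force}
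\|\nabla G\|\lesssim\|\varphi\|_\cH,\qquad|\jb{\chi_\ell\rho\Div F,G}|\lesssim|F|_\rho\|\varphi\|_\cH .
\end{equation}
Let $\ell\to\infty$. The contribution of the commutator tends to zero by \eqref{low}. Also $\chi_\ell\varphi\to\varphi$ in $\cH$, and $u_\kappa\nabla G\to u\nabla(\varphi/u)$ in $L^2$ by dominated convergence. With $P=\|u\nabla(\varphi/u)\|$ we obtain
\[
c\|\varphi\|_\cH^2+(\lambda-C_1)P^2\le C|F|_\rho\|\varphi\|_\cH+C\Lambda\alpha\|\varphi\|_\cH^2 .
\]
This settles the case $\lambda\ge\Lambda$. In general we may assume $\rho y\tw\in L^2$. Then
\[
P^2=-\int\varphi\,\frac{\cR\varphi}{u}=-\int\varphi\,(\rho\tw+2\nabla\rho\cdot\nabla\phi+\phi\Delta\rho)\lesssim\|\varphi\|_\cH\big(\|\rho y\tw\|+\alpha\|\varphi\|_\cH\big),
\]
and the lemma follows.
\end{proof}

The next lemma says that the vorticity stays near the wall.

\begin{lemma}\label{vort}
Let $\Lambda$ and $N$ be large, $0\le\lambda\le2\Lambda$, and let $\phi\in\cH$ solve $L_\lambda\phi=\Div F$ with $mF\in L^2$. If $m\omega\in L^2$, or if $\lambda\ge\Lambda$, then
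\[
\|\rho m\omega\|+\|\rho m\nabla\omega\|\lesssim\|\rho mF\|+\|\rho\phi\|_\cH .
\]
\end{lemma}

\begin{proof}
By \eqref{form} and \eqref{diff},
\begin{equation}\label{tweq}
\begin{gathered}
(x\p_x+\lambda)(u\tw)-y\tw_y-\Delta\tw+\mathbf B\cdot\nabla\tw+B_0\tw=\Div\tilde F,\\
\|\rho m\tilde F\|\lesssim\|\rho mF\|+\|\rho\phi\|_\cH .
\end{gathered}
\end{equation}
In particular $\tw\in H^1_{loc}(\Hh)$. Let $m_*(y)=\min\{m((y-h)_+),M\}$, where $0<h<1$. We take $M=\infty$ if $m\omega\in L^2$, and $M$ finite otherwise. In both cases $m_*\tw\in L^2$. Test \eqref{tweq} with $(\chi_\ell\rho m_*)^2\tw$. The terms in which $\chi_\ell$ is differentiated contribute at most $C\int_{r\ge\ell/4}(\rho m_*\tw)^2$ after Young's inequality, and this tends to zero as $\ell\to\infty$. We get
\[
\tfrac12\|\rho m_*\nabla\tw\|^2+\int\rho^2\tw^2\big[(\lambda u-C_2)m_*^2+ym_*m_*'-C_2(m_*')^2\big]\le C\|\rho m\tilde F\|^2,
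\]
where $C_2$ is independent of $N$, $\lambda$ and $\alpha$. We require $\Lambda\ge C_2+2$ and $N\ge C_2+2$. As $y\to\infty$ we have $u\to1$ and $m_*'/m_*\to0$, and also $ym_*'/m_*\to N$ if $M=\infty$. So in both cases there is $y_0$, independent of $h$ and $M$, such that the bracket is at least $m_*^2$ for $y\ge y_0$. For $y\le y_0$ the bracket is bounded, and $\|\rho\tw\|\lesssim\|\rho\phi\|_\cH$. Let $h\to0$ and $M\to\infty$, and use \eqref{diff}.
\end{proof}

The parameters $\Lambda$, $N$, $\alpha$ are now fixed. By Lemmas \ref{stream} and \ref{vort}, every solution $\phi\in\cH$ of $L_\lambda\phi=\Div F$ satisfies
\begin{equation}\label{damped}
\|\phi\|_\rho\lesssim|F|_\rho\qquad\text{if }\Lambda\le\lambda\le2\Lambda .
\end{equation}
This implies the Liouville theorem at the stagnation point.

\begin{lemma}\label{LiouH}
Let $0\le\lambda\le\Lambda$. If $\phi\in\cH$, $\|\phi\|_1<\infty$ and $L^H_\lambda\phi=0$, then $\phi=0$.
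\end{lemma}

\begin{proof}
Let $A$ be the Fourier multiplier in $x$ with symbol $A(k)=\big(k^2/(k_0^2+k^2)\big)^{\Lambda/2}$, where $k_0\ge1$. It is bounded for the norm $\|\cdot\|_1$. It commutes with $\cR$ and with all terms of $L^H_\lambda$ except $x\p_x$. The commutator $[A,x\p_x]$ has symbol
\[
kA'(k)=\Lambda A(k)-\frac{\Lambda k^2}{k_0^2+k^2}A(k).
\]
Therefore
\[
L^H_{\lambda+\Lambda}A\phi=\p_xF_1,\qquad F_1=-\Lambda\p_x(k_0^2-\p_x^2)^{-1}\cR A\phi .
\]
By \eqref{damped} with $\rho=1$ and Plancherel's theorem,
\[
\|A\phi\|_1\lesssim\|\jb y^NF_1\|\lesssim k_0^{-1}\|A\phi\|_1 ,
\]
with constants independent of $k_0$. So $A\phi=0$ when $k_0$ is large. Since $\phi(\cdot,y)\in L^2(\R)$ and $A(k)\neq0$ for $k\ne0$, we get $\phi=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Prop}]
We first show that, for small $\delta$,
\begin{equation}\label{apriori}
\|\phi\|_\X\lesssim\|F\|_\Y\quad\text{whenever }\phi\in\X,\quad L_\lambda\phi=\Div F,\quad0\le\lambda\le\Lambda .
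\end{equation}
Lemmas \ref{stream} and \ref{vort} give $\|\phi\|_\rho\lesssim|F|_\rho+\|\rho y\tw\|$. The part of the last norm where $y\notin I=[1/M,M]$ is at most $CM^{-1}\|\phi\|_\rho$. We fix $M$ large and absorb it. Summing over dyadic annuli with \eqref{rho}, we obtain
\begin{equation}\label{garding}
\|\phi\|_\X\lesssim\|F\|_\Y+\sup_{R\ge1}R^\alpha\|\tw\|_{L^2(R\le r\le2R,\ y\in I)} .
\end{equation}

Suppose that \eqref{apriori} fails. Then there are $\delta_j\to0$, $\lambda_j\to\lambda$ and solutions with $\|\phi_j\|_\X=1$ and $\|F_j\|_\Y\to0$. By \eqref{garding} there are $R_j\ge1$ such that
\begin{equation}\label{mass}
R_j^\alpha\|\tw_j\|_{L^2(R_j\le r\le2R_j,\ y\in I)}\ge c>0 .
\end{equation}
We pass to subsequences without comment.

\emph{Case 1: $R_j$ is bounded.} We have $\phi_j\rightharpoonup\phi$ in $\cH$, with $\|\phi\|_1<\infty$. The $\tw_j$ are bounded in $H^1_{loc}(\Hh)$, so \eqref{mass} gives $\phi\ne0$. By Proposition \ref{approx}, the translate $\phi(x-e(0),y)$ is annihilated by $L^H_\lambda$. This contradicts Lemma \ref{LiouH}.

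\emph{Case 2: $R_j\to\infty$.} For one choice of sign, \eqref{mass} holds on $\{\pm x>0\}$, with $c/2$ in place of $c$. Let $\pm\delta_jR_j\to s_*\in[-\infty,\infty]$, and put
\[
(\Phi_j,\Theta_j)(\sigma,y)=R_j^{1/2+\alpha}(\phi_j,\tw_j)(\pm R_j\sigma,y),\qquad\sigma>0 .
\]
The functions $\Phi_j$, $\p_y\Phi_j$, $\p_y^2\Phi_j$ are bounded in $L^2_{loc}((0,\infty)\times[0,\infty))$. Let $\Phi$ be a weak limit. Then $\Phi=\Phi_y=0$ on $y=0$. Since $\p_x=\pm R_j^{-1}\p_\sigma$, the rescaled $\omega_j$ converge weakly to $\Phi_{yy}$. Using the weight $\rho_{\tau R_j}$ for each $\tau>0$, we see that $\Phi$ satisfies \eqref{growth}.

By \eqref{aexp}, \eqref{taylor} and Proposition \ref{profile}, we have
\[
\frac{\p_y\Psi_a}{x}\to u,\qquad\p_x\Psi_a\to v,\qquad\frac{\Delta\Psi_a}{x}\to u_y,\qquad xa_1\to2(1-\beta),\qquad\ba\to0
\]
in $C^\infty_{loc}$ in the variables $(\sigma,y)$. Here $a_1$ is the first component of $\ba$, and the limits are evaluated at $s=s_*\sigma$. Moreover $x\p_x=\sigma\p_\sigma$, and the rescaled $F_j$ tend to zero in $L^2_{loc}((0,\infty)^2)$. Passing to the limit in \eqref{L} and comparing with \eqref{Py}, we find
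\[
\p_y\cP_*\Phi+\lambda(u_*\Phi_{yy}-u_{*yy}\Phi)=0 .
\]
Lemma \ref{LiouP} gives $\Phi=0$. Hence $\Theta_j\rightharpoonup0$ locally.

This convergence is in fact strong. Let $\chi\in C_c^\infty((0,\infty)^2)$ equal one on $[\frac12,2]\times I$, and let $z_j=\chi\sigma u\Theta_j$. The functions $z_j$, $\p_yz_j$ and $R_j^{-1}\p_\sigma z_j$ are bounded in $L^2$. By \eqref{tweq},
\[
\p_\sigma z_j=g_0+R_j^{-1}\p_\sigma g_1+\p_yg_2,
\]
with $g_0,g_1,g_2$ bounded in $L^2$. Let $(k,l)$ be the Fourier variables and $\Xi=1+|k|/R_j+|l|$. Then
\[
\int|k|\,|\hat z_j|^2\le\|\Xi\hat z_j\|_{L^2}\,\|\Xi^{-1}k\hat z_j\|_{L^2}\lesssim1 .
\]
Thus $z_j$ is bounded in $H^{1/2}(\R^2)$ and has fixed compact support. So $z_j\to0$ in $L^2$, which contradicts \eqref{mass}. This proves \eqref{apriori}, and with it uniqueness.

For existence, take first $\lambda=\Lambda$. By Lemma \ref{quot}, the form $(\phi,\phi')\mapsto-\jb{L_\Lambda\phi,\phi'/u_\kappa}$ is coercive on $H^2_0(\Hh_\ell)$. The Lax--Milgram theorem gives a solution of $L_\Lambda\phi_\ell=\Div F$ in $\Hh_\ell$. Estimating the force as in \eqref{force}, we get $\|\phi_\ell\|_\cH\lesssim|F|_1$. A weak limit as $\ell\to\infty$ solves the equation in $\Hh$, and it belongs to $\X$ by \eqref{damped}. Finally, $\cR:\X\to\Y$ is bounded and \eqref{apriori} is uniform in $\lambda$. A Neumann series therefore carries solvability from $\lambda=\Lambda$ to $\lambda=0$ in finitely many steps.
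\end{proof}

\section{Proof of the main theorems}

\begin{proof}[Proof of Theorem \ref{main1}]
The last assertion is contained in Proposition \ref{profile}. The function $\Psi_a+\phi$ solves \eqref{NPsi} if $\phi\in\X$ and
\begin{equation}\label{nonlin}
L\phi=-\cN(\Psi_a)-\Div\cQ(\phi,\phi),\qquad\cQ(\phi,\phi')=\Delta\phi\,\big(-\ba\cdot\nabla^\perp\phi',\ \nabla^\perp\phi'\big).
\end{equation}
For $g,h\in H^1_0(\Hh)$ we have
\[
\int\frac{g^2h^2}{y^2}\le\int_\R\sup_y\frac{g^2}{y}\,dx\cdot\sup_x\int_0^\infty\frac{h^2}{y}\,dy\le2\|g_y\|^2\,\|h_x\|\,\Big\|\frac hy\Big\|\lesssim\|g\|_{H^1}^2\|h\|_{H^1}^2 .
\]
We apply this with $h=\nabla\phi'$, and we use $H^1\subset L^4$. This gives
\[
|\cQ(\phi,\phi')|_\rho\lesssim\big(\|\rho\Delta\phi\|+\|\rho m\Delta\phi\|_{H^1}\big)\|\phi'\|_\cH,\qquad\text{so}\qquad\|\cQ(\phi,\phi')\|_\Y\lesssim\|\phi\|_\X\|\phi'\|_\X .
\]
By \eqref{res},
\[
\|\cN(\Psi_a)\|_\Y\lesssim\big\|\jb x^\alpha\delta\jb{\delta x}^{-1}\big\|_{L^2(\R)}\lesssim\delta^{1/2-\alpha}.
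\]
For small $\delta$, Proposition \ref{Prop} and the contraction principle give a solution of \eqref{nonlin} with
\begin{equation}\label{small}
\|\phi\|_\X\lesssim\delta^{1/2-\alpha}.
\end{equation}
It is unique in a ball of $\X$ whose radius does not depend on $\delta$.

We turn to pointwise bounds. Fix a point of $\overline\Hh$, let $r_0$ be the value of $r$ there, and put $E=r_0^{-\alpha}\delta^{1/2-\alpha}$. Let $\mathcal D_h$ be the intersection of $\Hh$ with the disc of radius $h$ about this point. By \eqref{small},
\begin{equation}\label{loc}
\|\nabla^2\phi\|_{L^2(\mathcal D_1)}+\|\nabla\phi\|_{L^q(\mathcal D_1)}\le C_qE,\qquad2\le q<\infty .
\end{equation}
We take $h=r_0^{-1}$. For a point on the wall we may also take $h=r_0^{-1/2}$. In both cases \eqref{str1} and \eqref{str2} give $|\nabla\Psi_a|\lesssim h^{-1}$ and $|(\nabla-\ba)\Delta\Psi_a|\lesssim h^{-2}$ in $\mathcal D_h$. Since $\nabla^\perp\Psi_a$ and $\ba$ are divergence free, \eqref{nonlin} reads $\Delta^2\phi=\Div H$ in $\mathcal D_h$, where
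\[
h^2|H_0|+h|H_1|+h|H_2|\lesssim(1+h|\nabla\phi|)|\nabla^2\phi|+|\nabla\phi|+h^2\delta .
\]
Let $\|\cdot\|_{q,h}$ be the $L^q$ norm on $\mathcal D_h$ for the normalized measure. By \eqref{loc}, $\|\nabla^2\phi\|_{2,h}+\|\nabla\phi\|_{q,h}\lesssim E/h$. The local $W^{3,q}$ estimate for the bi-Laplacian with Dirichlet conditions \cite{ADN} therefore gives
\[
h\|\nabla^3\phi\|_{q,h'/2}\lesssim\big\|(1+h|\nabla\phi|)\nabla^2\phi\big\|_{q,h'}+E/h,\qquad h'\in\{h,h/2\}.
\]
Use this with $q=\frac32$ and then with $q=3$. Since $\|h\nabla\phi\|_{6,h}\lesssim1$, Sobolev's inequality yields first $\|\nabla^2\phi\|_{6,h/2}\lesssim E/h$ and then $\|\nabla^2\phi\|_{\infty,h/4}\lesssim E/h$. Further bootstrapping shows that $\phi$ is smooth on $\overline\Hh$.

With $h=r_0^{-1}$, and $q=2/\alpha$ in \eqref{loc}, we get $|\nabla\phi|\lesssim E+h^{-\alpha}E$ at the given point. With $h=r_0^{-1/2}$ we get a bound for $\nabla^2\phi$ on the wall. Thus
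\begin{equation}\label{point}
\|\nabla\phi\|_{L^\infty}\lesssim\delta^{1/2-\alpha},\qquad|\nabla^2\phi(x,0)|\lesssim(\delta\jb x)^{1/2-\alpha}\le\jb s^{1/2}.
\end{equation}
Now \eqref{est1} and \eqref{est2} follow from \eqref{vel}, \eqref{str1}, \eqref{str2} and \eqref{point}.
\end{proof}

\begin{remark}
By \eqref{point}, the velocity differs from that of $\Psi_a$ by $O(\e^{3/4-\alpha/2}/|Z'|)$. So the corrections of order $\se$, due to displacement and curvature as in \cite{VD}, are justified as well. Also $\Psi\to(x+e(0))f_1(y)$ in $C^1_{loc}(\overline\Hh)$. That is, the flow near the stagnation point is asymptotically the Hiemenz flow.
\end{remark}

\begin{proof}[Proof of Corollary \ref{parabola}]
Condition \eqref{HZ} holds with $\beta_\infty=0$ and $\mu=1$. With $\sigma=s+k$,
\[
\beta=\frac{1+k\sigma}{1+\sigma^2}\ge\frac{1-\sqrt{1+k^2}}2>\beta_* .
\]
So Theorem \ref{main1} applies, and \eqref{est1} gives
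\[
|\mathbf U^\e-[1,0]|\lesssim|f_y(\xi,\eta/\se)-1|+\jb\zeta^{-1}.
\]
The right side tends to zero as $\eta\to\infty$, uniformly in $\xi$. This is the meaning of the last assertion: the distance from the body is measured by the parabolic coordinate $\eta$, since the layer widens downstream.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Let $\chi\ge0$ be smooth, even and supported in $[-1,1]$, with $\chi(0)=1$. For large $T$ define
\[
\Gamma(\zeta)=\frac1\pi\int_\R\frac{\sigma\chi(\sigma)}{\sigma-\zeta}\,d\sigma,\qquad Z(\zeta)=\frac{\zeta^2}2+T\big(\Gamma(\zeta/T)-\Gamma(0)\big).
\]
We have $\Gamma\in S^{-2}(\overline\Hh)$, $\Gamma(-\bar\zeta)=\overline{\Gamma(\zeta)}$ and $\im\Gamma(s)=s\chi(s)$. In particular $\Gamma'(0)=i$. Hence
\[
|Z'-(\zeta+i)|\le C|\zeta|/T,\qquad|Z''-1|\le C/T,\qquad\beta(s)=\frac1{1+s^2}+O(1/T).
\]
Fix $T$ large. Then \eqref{HZ} holds with $\beta_\infty=0$ and $\mu=1$, and $\inf\beta>\beta_*$.

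On the positive imaginary axis, $Z$ is real and decreases from $0$ to $-\infty$. On the positive real axis, $\re Z$ increases from $0$ to $\infty$, and $\im Z=s\chi(s/T)$. So $Z$ maps the boundary of the first quadrant bijectively onto the graph of a continuous function $\mathfrak h_0\ge0$ with compact support in $[0,\infty)$. Since $Z=\zeta^2/2+O(1)$, the argument principle shows that the quadrant is mapped bijectively onto the region above this graph. By reflection, $Z$ maps $\Hh$ bijectively onto the complement of $K_0=\{X\ge0,\ |Y|\le\mathfrak h_0(X)\}$.

Apply Theorem \ref{main1} with the fixed viscosity $\e_0$. From here on the constants may depend on $\e_0$. The solution is bounded. Let $z=X+iY=Z(\zeta)$ be large, and let $\xi'+i\eta'$ be the root of $2z$ in the same closed quadrant as $\zeta$. Then $\xi'+i\eta'=\zeta+O(|\zeta|^{-1})$ and $Z'=\zeta+O(|\zeta|^{-1})$. By \eqref{est1} and $f_y-f_0'\in\cS^{-1}$,
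\[
U^{\e_0}+iV^{\e_0}=f_0'(\eta'/\sqrt{\e_0})+O(|z|^{-1/2}).
\]
We have $|z|=X+\eta'^2$. If $X\ge|z|/2$, then $|Y|/\sqrt{2X}=\eta'(1+\eta'^2/(2X))^{1/2}$. Otherwise $\eta'^2\ge|z|/2$, and $|Y|/\sqrt{2X}\ge\eta'$ when $X>0$. In both cases the rapid decay of $f_0''$ gives $f_0'(\eta'/\sqrt{\e_0})=u_B^{\e_0}+O(|z|^{-1})$. This proves \eqref{est3} for $\e=\e_0$. Similarly, \eqref{est4} for $\e=\e_0$ follows from \eqref{est2}.

Finally, put $K=\e_0^{-1}K_0$ and $\mathbf U^\e(z)=\mathbf U^{\e_0}(\e_0z/\e)$. This solves \eqref{NS} outside $\e K$. Both \eqref{est3} and \eqref{est4} are invariant under this scaling.
\end{proof}

\appendix
\section{The Prandtl equations}

Here we prove Proposition \ref{profile} and Lemmas \ref{linPr} and \ref{LiouP}. We treat $s>0$ and $s<0$ separately and put $t=\log|s|$, so that $D=\p_t$. The linearization of \eqref{VM} is
\[
\cL=\p_t-p\p_p-\sqrt w\,\p_p^2+2\beta-\frac{w_{pp}}{2\sqrt w}.
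\]
Let $w_b(p)$ be the von Mises form of $f_b$, and let $\cL_b$ be the corresponding operator. For $b\ge0$ put $H_b=pw_b'>0$. Then $-\sqrt{w_b}\,w_b''=H_b+2b(1-w_b)$, so $w_b$ is concave. Differentiating $w_b(\lambda p)$ at $\lambda=1$ gives
\begin{equation}\label{Hb}
\cL_bH_b=-2\sqrt{w_b}\,w_b''\ge2H_b .
\end{equation}

Near a point $(t_0,p_0)$ we use the \emph{local variables}
\[
\big((t-t_0)p_0^{-3/2},\ p/p_0\big)\quad\text{if }p_0\le1,\qquad\big(t-t_0,\ p\exp(t-t_0)-p_0\big)\quad\text{if }p_0>1 .
\]
Under \eqref{att}, the equation for $w/\hat p_0$ is uniformly parabolic in these variables, on a cylinder of fixed size. By \emph{interior estimates} we mean the Krylov--Safonov and Schauder estimates on such cylinders \cite{Li}. They bound all derivatives of $w/\hat p_0$ in the local variables. In particular $|w_p|\lesssim1$.

\begin{lemma}\label{A1}
Let $w$ satisfy \eqref{VM} and \eqref{att}.
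\begin{enumerate}
\item[(i)] We have $0\le1-w\lesssim\jb p^{-n}$ for every $n$.
\item[(ii)] In $C^\infty_{loc}(0,\infty)$, $w\to w_1$ as $t\to-\infty$ and $w\to w_{\beta_\infty}$ as $t\to\infty$.
\item[(iii)] We have $|w_{pp}|\lesssim\hat p^{\,\theta-1}$ for some $\theta\in(0,\frac12)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The bounded function $z=1-w$ solves $z_t-pz_p-\sqrt wz_{pp}+2\beta z=0$. So does $j(t)=\exp(-2\int_0^t\beta\,dt)$, which tends to $\infty$ as $t\to-\infty$. For $n>2\sup|\beta|$, the function $p^{-n}$ is a supersolution on some region $p\ge p_n$. For every $\kappa>0$, the maximum principle gives $z\ge-\kappa j$ everywhere, and $z\le(p_n/p)^n+\kappa j$ for $p\ge p_n$. Let $\kappa\to0$.

(ii) We compare with similarity solutions, as in \cite{Se}. Any limit of translates of $w$, as $t\to\pm\infty$, solves \eqref{VM} for all $t$ with a constant $\beta=b\ge0$. It satisfies \eqref{att} and (i). Call it $w$ again. We must show that $w=w_b$.

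Let $\lambda(t)>0$ solve $\lambda'=\lambda(1-\lambda^2)$, and let $\bar w=w_b(\lambda p)$. Then
\[
\bar w_t-p\bar w_p-\sqrt{\bar w}\,\bar w_{pp}-2b(1-\bar w)=2b(\lambda^2-1)(1-\bar w).
\]
The linear equation for $w-\bar w$ has the zero-order coefficient $2b-\bar w_{pp}/(\sqrt w+\sqrt{\bar w})\ge0$. So $\sup_p(w-\bar w)_+$ is nonincreasing in $t$ if $\lambda>1$, and $\sup_p(\bar w-w)_+$ is nonincreasing if $\lambda<1$.

In the first case let $\lambda(t_0)\to\infty$. The supremum at time $t_0$ tends to zero, because $w\le\min(1,Cp)$. Hence $w(t,p)\le w_b\big((1-e^{2(t_0-t)})^{-1/2}p\big)$ for $t>t_0$. Letting $t_0\to-\infty$ gives $w\le w_b$. In the second case fix $t$ and $\lambda(t)<1$. As $t_0\to-\infty$ we have $\lambda(t_0)\to0$, and the supremum at time $t_0$ tends to zero by (i). Hence $w(t,p)\ge w_b(\lambda(t)p)$. Letting $\lambda(t)\to1$ gives $w\ge w_b$.

(iii) We adapt Krylov's boundary oscillation argument \cite{Kr}. For $h\le1$, let $m_0$ and $o(h)$ be the infimum and the oscillation of $w/p$ on $(t_0-h^{3/2},t_0]\times(0,h)$. Put $\tau=(t-t_0)h^{-3/2}$ and $q=p/h$. The two functions $(w-m_0p)/h$ and $o(h)q-(w-m_0p)/h$ are nonnegative, and both satisfy
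\begin{equation}\label{osc}
z_\tau-Az_{qq}=\pm h^{1/2}\big(pw_p+2\beta(1-w)\big)=O(h^{1/2}),\qquad A=\sqrt{w/h}\asymp\sqrt q .
\end{equation}
Let $z$ be one of them which is at least $o(h)/4$ at $(\tau,q)=(-\frac34,\frac12)$. Fix $q_0\le\frac18$ so small that $\underline z=q+q^{5/4}+\tau-\tau_1$ satisfies $\underline z_\tau-A\underline z_{qq}\le-1$ for $q\le q_0$.

Suppose that $o(h)\ge C'h^{1/2}$ with $C'$ large. Harnack's inequality gives $z\ge c\,o(h)$ on $[-\frac12,0]\times\{q_0\}$. For $\tau_1\in[-\frac14,0]$, comparison on $[\tau_1-\frac14,\tau_1]\times[0,q_0]$ gives $z\ge c\,o(h)\underline z$. Thus $z(\tau_1,q)\ge c\,o(h)q$ for $q\le q_0$. So in every case
\[
o(q_0h)\le(1-c)\,o(h)+C'h^{1/2}.
\]
Iteration gives $o(h)\lesssim h^\theta$. The Schauder estimate for \eqref{osc} then gives $|z_{qq}(0,\frac12)|\lesssim h^\theta$, which is (iii).
\end{proof}

We say that an operator $\cM=\p_t-p\p_p-A\p_p^2+c$, with smooth coefficients on $\R\times(0,\infty)$, is \emph{of Prandtl type} if
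\[
A\asymp\hat p^{1/2},\qquad|c|\lesssim\hat p^{\,\theta-3/2},
\]
and if, as $t\to\pm\infty$, its coefficients converge locally uniformly in $p$ to those of $\cL_{b_\pm}$, for some $b_\pm\ge0$. The operators $\cL_b$ with $b\ge0$ are of Prandtl type, and so is $\cL$ by Lemma \ref{A1}.

\begin{lemma}\label{A2}
Let $\cM$ be of Prandtl type, $0<a<1$ and $n\ge n_0:=3+\sup_{p\ge1}|c|$. Let $B(p)>0$ be smooth, equal to $p^a$ for small $p$ and to $p^{-n}$ for large $p$. Let $g(t)\ge0$ be smooth with $g'\ge-\frac74g$, and let $F$ be smooth with $|F|\le g\hat p^{-3/2}B$.
\begin{enumerate}
\item[(i)] The equation $\cM z=F$ has a solution with $|z|\le CgB$.
\item[(ii)] Let $z$ be any solution which, on bounded intervals of $t$, is bounded and tends to zero uniformly as $p\to0$. If
\[
\liminf_{t\to-\infty}\ e^{7t/4}\sup_p\frac{|z|}{B}=0,
\]
then $|z|\le CgB$. In particular $z=0$ if $F=0$.
\end{enumerate}
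The constant $C$ is uniform over families of operators which satisfy the definition uniformly.
\end{lemma}

\begin{proof}
We construct $\bar z\asymp B$ such that
\begin{equation}\label{barrier}
(\cM-\tfrac74)\bar z\ge\hat p^{-3/2}B .
\end{equation}
For $p$ outside a compact subset of $(0,\infty)$ we have $(\cM-\frac74)B\gtrsim\hat p^{-3/2}B$. Indeed, $-AB''$ dominates for small $p$, and $-pB'=nB$ dominates for large $p$. The same holds for $\cL_{b_\pm}$. By \eqref{Hb}, there is a constant $M$ such that
\[
(\cL_{b_\pm}-\tfrac74)(B+MH_{b_\pm})>0\quad\text{on }(0,\infty).
\]
Let $\chi_\pm(t)\ge0$ be smooth, equal to $1$ for $\pm t\ge1$ and to $0$ for $\pm t\le0$. Put $B_1=B+M\sum_\pm\chi_\pm H_{b_\pm}$. The function $(\cM-\frac74)(\chi_\pm H_{b_\pm})$ is $O(p^{\theta-1/2})$ as $p\to0$ and decays rapidly as $p\to\infty$. So $(\cM-\frac74)B_1\gtrsim\hat p^{-3/2}B$ for $p$ outside a larger compact set $J$. By the convergence of the coefficients, this also holds for $p\in J$ and $|t|\ge T$, if $T$ is large. Let $k(t)$ be bounded and nondecreasing, with $k'$ large on $[-T,T]$. Then a multiple of $e^{k(t)}B_1$ satisfies \eqref{barrier}.

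It follows that $\cM(g\bar z)\ge|F|$. For (i), solve on $[-j,j]\times[1/j,j]$ with zero data, and let $j\to\infty$.

For (ii), note that $e^{Ct}(1+p^{\theta/2})$ is a strict supersolution when $C$ is large. On bounded intervals of $t$ it is bounded away from zero and tends to infinity with $p$. Hence the maximum principle holds for bounded functions on $[t_1,t_2]\times(0,\infty)$. Given $\kappa>0$, there are arbitrarily negative $t_1$ at which $|z|\le\kappa e^{-7t_1/4}\bar z$. Therefore $|z|\le(g+\kappa e^{-7t/4})\bar z$ everywhere. Let $\kappa\to0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{profile}]
\emph{Existence.} Let $b=\inf\beta>\beta_*$. Then $w_b\asymp\hat p$ is a subsolution of \eqref{VM}, and $1$ is a supersolution. If $p_1$ is small, then $\bar w=2p_1^{-1}(p-p^{4/3})$ is a supersolution on $p\le p_1$. Indeed, $-\sqrt{\bar w}\,\bar w''\gtrsim p_1^{-5/3}$, while the other terms are bounded. Also $\bar w\ge w_b$ there, and $\bar w(p_1)\ge1$. Solve \eqref{VM} on $[-j,j]\times[1/j,j]$ with data $w_b$ on the parabolic boundary \cite{Li}. The problem is uniformly parabolic for $w_b\le w\le1$. Comparison gives these two bounds, and also $w\le\bar w$ for $p\le p_1$. By interior estimates, a subsequence converges as $j\to\infty$ to a solution satisfying \eqref{att}.

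\emph{Uniqueness.} By Lemma \ref{A1}, the difference of two solutions satisfying \eqref{att} is $O(B)$ and is annihilated by an operator of Prandtl type. It vanishes by Lemma \ref{A2}.

\emph{Tangential derivatives.} Write $z\prec g\hat p^\gamma$ if $z$ and each of its derivatives in the local variables is $O(g\hat p^{\gamma'}\jb p^{-n})$, for all $\gamma'<\gamma$ and all $n$. By Lemma \ref{A1}(i) and interior estimates, $1-w\prec1$ and $w_{pp}\prec\hat p^{-1}$. Put
\[
D_k=s^k\p_s^k=D(D-1)\cdots(D-k+1),\qquad g_k=|s|^k\jb s^{-k-\mu}\ \ (k\ge1),\qquad g_0=1 .
\]
Then $g_k'\ge-g_k$, $g_jg_k\le g_{j+k}$ and $|D_k\beta|\lesssim g_k$. We claim that
\begin{equation}\label{Dk}
D_kw\prec g_k\hat p\qquad(k\ge1).
\end{equation}
At each step below, Lemma \ref{A2} gives the pointwise bound, and interior estimates then give the local derivatives.

Let a superscript $h$ denote translation in $t$ by $h\in(0,1]$. The quotient $z=(w^h-w)/h$ solves
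\[
z_t-pz_p-\sqrt{w^h}\,z_{pp}+\Big(2\beta^h-\frac{w_{pp}}{\sqrt w+\sqrt{w^h}}\Big)z=2\,\frac{\beta^h-\beta}{h}(1-w).
\]
These operators are uniformly of Prandtl type. Lemma \ref{A2}(ii) gives \eqref{Dk} for $k=1$.

Let $k\ge2$, and assume \eqref{Dk} for smaller indices. We have $\cL D_kw=F_k$, where $F_k$ is a linear combination of terms
\[
D_j\beta\,D_{k-j}(1-w)\quad(j\ge1),\qquad\sqrt w\,D_jw_{pp}\prod_i\frac{D_{j_i}w}{w}\quad\Big(j+\sum_ij_i=k,\ \ j<k,\ \ 1\le j_i<k\Big).
\]
Hence $F_k\prec g_k\hat p^{-1/2}$. Take a difference quotient in $t$ of the equation $\cL D_{k-1}w=F_{k-1}$. The new right side is controlled by tangential derivatives of $w$ and $w_{pp}$ of order at most $k-1$. So it is $\prec\hat p^{-1/2}$, uniformly in $h$. Lemma \ref{A2}(ii) with constant $g$ gives $D_kw\prec\hat p$. We may now apply Lemma \ref{A2}(ii) to $D_kw$ itself, with $g$ a multiple of $g_k$. This proves \eqref{Dk}.

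\emph{Regularity at the wall.} Solve \eqref{VM} for $w_{pp}$ and use \eqref{Dk}. This gives $D_kw_{pp}\prec g_k\hat p^{-1/2}$ for $k\ge0$, which is integrable at $p=0$. Hence $|D_kw_p|+|D_kw|/p\lesssim g_k$. For $p\le1$ put $p=\varrho^2$ and $w=\varrho^2M$. Then $M\asymp1$, and $D_kM$ and $\varrho D_kM_\varrho$ are $O(g_k)$. The equation becomes
\[
\varrho M_{\varrho\varrho}+3M_\varrho=J,\qquad J=4M^{-1/2}\big(\varrho^2DM-\varrho^2M-\tfrac12\varrho^3M_\varrho-2\beta(1-\varrho^2M)\big).
\]
Since $\varrho^3M_\varrho\to0$, we get $M_\varrho=\int_0^1\sigma^2J(t,\sigma\varrho)\,d\sigma$. For $j\ge1$, the differential equation expresses $\varrho\,\p_\varrho^{j+1}M$ through $\varrho$-derivatives of order at most $j$. The integral formula then bounds $\p_\varrho^{j+1}M$. By induction on $j$, $|D_k\p_\varrho^jM|\lesssim g_k$ for all $j$ and $k$.

\emph{Regularity at the stagnation point.} By the above, $w$ and $M$ are smooth up to $s=0$ from each side. Both limits of $w$ equal $w_1$. Suppose that the one-sided $s$-derivatives agree up to order $k-1$, and let $z(p)$ be the jump of $\p_s^kw$. Differentiating \eqref{VM} gives $\cL_1(e^{kt}z)=0$. So $z=0$ by Lemma \ref{A2}.

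Finally, integration in $s$ from $\pm\infty$ shows that $w-w_{\beta_\infty}$ obeys the above bounds with the factor $\jb s^{-\mu}$. We return to the variable $y$ by
\[
y=2\int_0^\varrho M^{-1/2}d\varrho\quad(p\le1),\qquad y=p+\int_0^p(w^{-1/2}-1)\,dp .
\]
Since $f=p$ and $f_y=\sqrt w$, the stated properties follow.
\end{proof}

The two lemmas rest on the von Mises unknown $W=u\phi_y-u_y\phi$. We have
\begin{equation}\label{PW}
\cP\phi=DW-\frac vuW_y-\Big(\frac{W_y}u\Big)_y+\Big(2\beta-1-\frac{u_{yy}}{u^2}\Big)W=(\cL-1)W .
\end{equation}
Indeed, the first two expressions differ by $\phi/u$ times
\[
u_{yyy}+vu_{yy}-uDu_y+(1-2\beta)uu_y,
\]
which vanishes by the $y$-derivative of \eqref{Pr}. The second equality is the change of variables $p=f(s,y)$.

\begin{proof}[Proof of Lemma \ref{linPr}]
The equation $(\cL-1)W=F$ is the same as $\cL(e^{-t}W)=e^{-t}F$. Lemma \ref{A2}(i), with $g$ a multiple of $e^{-t}$, gives a solution $W\prec\hat p$ on each side of $s=0$. We now repeat the last three steps of the preceding proof, with $\tilde g_k=|s|^k\jb s^{-k}$.

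Suppose that $D_jW\prec\tilde g_j\hat p$ for $j<k$. Then $(\cL-1)D_kW\prec\tilde g_k\hat p^{-1/2}$. Apply Lemma \ref{A2}(ii), first to $e^{-t}$ times the difference quotients of $D_{k-1}W$, and then to $e^{-t}D_kW$. The weights $e^{-t}$ and $e^{-t}\tilde g_k$ are allowed there. We get $D_kW\prec\tilde g_k\hat p$. The singular zero-order term equals $-\frac12\sqrt w\,w_{pp}\cdot W/w$, which is a smooth multiple of $W/\varrho^2$. So the argument at the wall shows that $W/\varrho^2$ is smooth in $\varrho$, with the corresponding bounds.

By induction on $k\ge0$, the jump $z$ of $\p_s^kW$ at $s=0$ satisfies $\cL_1(e^{(k-1)t}z)=0$, so it vanishes. If $F(0,\cdot)=0$, then $W(0,\cdot)=0$ for the same reason. Thus $W/u^2\in\cS^0$, and by \eqref{PW} the function $\phi=u\int_0^yW/u^2$ has the required properties.
\end{proof}

\begin{proof}[Proof of Lemma \ref{LiouP}]
We drop the stars. The operator $\cL$ which belongs to $\cP_*$ is $\cL_1$, or $\cL_{\beta_\infty}$, or a translate in $t$ of the original $\cL$ on one of the two sides. So there is a common value of $n_0$ in Lemma \ref{A2}. We take $N_0=n_0+1$.

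Let $\kappa(s)=\|\jb y^N\phi_{yy}(s,\cdot)\|_{L^2_y}$. By the boundary conditions, by $\phi_y\in L^2_y$ and by Hardy's inequality,
\begin{equation}\label{Wb}
\begin{gathered}
|\phi|\lesssim\kappa,\qquad|\phi_y|\lesssim\kappa\jb y^{1/2-N},\\
|W|\lesssim\kappa\,\hat y^{3/2}\jb y^{1/2-N},\qquad\|W/y^2\|_{L^2_y(0,1)}\lesssim\kappa .
\end{gathered}
\end{equation}
Since $W_y=u\phi_{yy}-u_{yy}\phi$, the distribution $\cP\phi+\lambda W$ does not depend on $y$. Testing it with a function translated to $y=\infty$ shows that it is zero. By \eqref{PW}, $z=e^{(\lambda-1)t}W$ solves $\cL z=0$. In particular $z$ is smooth for $p>0$.

Let $t_0$ range over a bounded interval. Interior estimates and \eqref{Wb} show that $W$ is bounded for $p\ge1$. For $p_0\le1$ they give
\[
|W(t_0,p_0)|^2\lesssim p_0^{-5/2}\iint W^2\,dp\,dt\lesssim\iint\frac{W^2}{y^4}\,dy\,dt,
\]
where the integrals are taken over the local cylinder. By \eqref{growth} and \eqref{Wb}, the right side is bounded and tends to zero uniformly as $p_0\to0$.

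Finally, \eqref{growth} provides a sequence $s\to0$ along which $\kappa(s)\lesssim s^{-1/2-\alpha}$. Take $a=\frac34$ and $n=n_0$ in Lemma \ref{A2}. Along this sequence, \eqref{Wb} gives
\[
e^{7t/4}\sup_p\frac{|z|}B\lesssim s^{1/4-\alpha+\lambda}\to0 .
\]
Hence $W=0$. So $\phi=c(s)u$, and $\phi_y|_{y=0}=0$ forces $c=0$.
\end{proof}

\end{document}
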